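\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\title{The Shift of the Discrete Gaussian in Lozenge Tilings with Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study uniformly random lozenge tilings of large polygons with holes whose arctic curve is inscribed in the polygon. We prove that (1) the hole heights are asymptotically a discrete Gaussian whose shift is the vector of hole heights of the limit shape, with no correction of order one, and (2) the mean height in the liquid region equals the limit shape plus an explicit harmonic function, up to $o(1)$. Modulo integers, the shift is the Abel map of the tangency points, weighted by the positions of the sides. There may be any number of holes, and they need not be aligned.
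\end{abstract}

\section{Introduction}
\subsection{Overview}
In a random tiling of a domain with holes, the heights of the holes are random. Gorin \cite[Conjecture 24.2]{Gor} predicted that they form a discrete Gaussian vector in the limit, and he predicted its scale matrix. The other parameter, the \emph{shift}, was left open. Nicoletti \cite{Nic} computed it for Temperleyan domains and pointed out that no general formula had even been conjectured. The difficulty is one of precision. In a domain of size $N$ the hole heights are of order $N$ and fluctuate by order one. Finding the shift therefore amounts to finding the mean height up to $o(1)$, whereas the variational principle \cite{CKP} finds it up to $o(N)$.

Our main result determines the shift for polygons with holes. Here the limit shape is curved, there are frozen regions, and no exact formula for the inverse Kasteleyn matrix is available. The answer is that the shift is the limit shape itself, evaluated on the holes.

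The proof has two main ingredients. First, a triangle inequality for monomer partition functions shows that an approximate solution of the Kasteleyn equation with small \emph{relative} error is close to the true solution (Proposition~\ref{prop:stab}). Second, translation commutes with the inverse Kasteleyn matrix up to one rank-one term for each side in a given direction (Lemma~\ref{lem:transl}). It is thus enough to approximate finitely many solutions with sources on the boundary, and single contour integrals suffice for this.

Discrete Gaussians were found for tilings of a cylinder in \cite{ARV}, and for gaseous facets in \cite{BN}. Chelkak and Deiman \cite{CD} derive the discrete Gaussian form from general principles, leaving the shift unidentified. For polygons, the closest results are those of Borot, Gorin and Guionnet \cite{BGG} and of Huang \cite{Hua}. The former treat domains glued from trapezoids along a single line. The tiles on that line have an explicit law, from which they obtain discrete Gaussian filling fractions. Huang proves convergence of the centered height to the Gaussian free field in simply connected polygons, by patching local contour integrals into an approximate inverse Kasteleyn matrix. Our local solutions are in the same spirit.

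We also use the description of limit shapes from \cite{KO,ADPZ,BB}, contour manipulations from \cite{OR}, and path switching as in \cite{ALW}. The finite-rank structure of polygons is a theme of \cite{Oko}. The last step, from a Szeg\H{o} kernel to a discrete Gaussian, follows \cite{BN,Nic}.

We assume throughout that the arctic curve touches each side at an interior point. Tangency on the extension of a side, and angles other than $120^\circ$ and $300^\circ$, are not treated.

\subsection{Results}
Draw the triangular lattice in the plane $x_1+x_2+x_3=0$, with vertices at the integer points, and let $v_1,v_2,v_3$ be the standard basis of $\R^3$. Black triangles $b$ and white triangles $w$ are indexed by the points of $(\Z+\frac12)^3$ with coordinate sum $\frac12$ and $-\frac12$, respectively. The pair $w\sim w+v_i$ is an edge of \emph{type} $i$.

A step from a vertex by $v_2-v_3$, $v_3-v_1$ or $D:=v_1-v_2$ crosses an edge of type $i=1,2$ or $3$, respectively. Along it the \emph{height function} $h$ increases by $\mathbf 1[\text{the edge is a lozenge}]-\delta_{i3}$. It may be multivalued around the holes.

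Let $P$ be a polygon with $g$ holes and all angles equal to $120^\circ$ or $300^\circ$. Each side $s$ lies on a line $x_{i(s)}=c_s$, and $i(s)$ is its \emph{direction}. The side is \emph{upper} if $P$ lies locally in $x_{i(s)}<c_s$, and \emph{lower} otherwise. Let $P_N$ be tileable lattice polygons with the corresponding sides at $c_{s,N}=Nc_s+O(1)$.

The increments of $h$ along a boundary component add up to $\pm\sum c_{s,N}$, summed over its sides, with the same sign for all components. Hence $\sum_sc_{s,N}=0$. Also, the number $q_j$ of triangles in the $j$-th hole has the parity of the sum over its sides.

Let $\Sigma_+\subset\mathbb C$ be a bounded domain with boundary circles $A_0$ (outer), $A_1,\dots,A_g$, and let $\Sigma$ be its double. Let $z$ be a real meromorphic function on $\Sigma$ with $\Im z>0$ on $\Sigma_+$. Suppose that the points where $z=\infty,0,-1$ are labelled $p_s$ by the sides of direction $1,2,3$, respectively. Let $\eta$ be the differential with purely imaginary periods and simple poles of residue $c_s$ at the $p_s$. Define $\eta_N$ in the same way from the $c_{s,N}$.

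\begin{defn}\label{def:reg}
The polygon $P$ is \emph{regular} if these data can be chosen so that the following hold.
\begin{enumerate}
\item[(R1)] $\eta=X\,dz/(z(1+z))$, where $X$ has poles only at the poles of $z$.
\item[(R2)] The real solution $x(\zeta)$ of $x_2(1+z(\zeta))+x_3z(\zeta)=X(\zeta)$ is a diffeomorphism of $\Sigma_+$ onto an open set $L\subset P$, and it extends to a homeomorphism of the closures. The curve $x(A_j)$ meets $\partial P$ only at the points $x_s=x(p_s)$. These lie in the interiors of the sides $s$ of the $j$-th boundary component, in their cyclic order.
\item[(R3)] These curves are immersed, except for one ordinary cusp on each arc facing a $300^\circ$ corner.
\end{enumerate}
\end{defn}

This is the Kenyon--Okounkov description of a limit shape with inscribed arctic curve. The set $L$ is the liquid region, $z$ is the complex slope, and the condition on the periods says that the entropy is stationary when a hole is raised. The set $P\setminus\overline L$ consists of one \emph{pocket} at each corner, bounded by two pieces of sides and an arc of $\partial L$.

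Write $\zeta(x)$ for the inverse of $x(\zeta)$, and define
\begin{equation}\label{eq:hstar}
h_N^*(y)=\frac1\pi\Im\Big(y_2\log z+y_3\log(1+z)-\int^\zeta\eta_N\Big).
\end{equation}
Here $\zeta=\zeta(y/N)$ in the liquid region. In a pocket, $\zeta$ is any point of its arc. For $P_N=NP$, this is $N$ times the limit shape.

In a pocket, $h_N^*$ is affine with the slope of a frozen tiling. Moving $\zeta$ past $p_s$ changes it by $\pm(y_{i(s)}-c_{s,N})$, which vanishes on the side $s$. So $h-h^*_N$ is single-valued and is constant on each boundary component. We normalize it to vanish on the outer one.

Let $Z_j$ and $\mathsf e_{N,j}$ be the increments of $h$ and $h^*_N$ along a fixed cut from the outer boundary to the $j$-th hole, and put $Y=Z-\mathsf e_N$. Let $f_j$ be the harmonic measure of $A_j$ in $\Sigma_+$, and set
\[
\tau_{ij}=\frac12\int_{\Sigma_+}\nabla f_i\cdot\nabla f_j .
\]
Let $\omega_j$ be the holomorphic differentials dual to the counterclockwise circles $A_1,\dots,A_g$.

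\begin{theorem}\label{thm:main}
Let $P$ be regular. For a uniformly random tiling of $P_N$,
\[
\sum_{n\in\Z^g}\Big|\mathbb P(Z=n)-\frac1{C_N}\exp\big(-\pi(n-\mathsf e_N)\cdot\tau(n-\mathsf e_N)\big)\Big|\longrightarrow0,
\]
where $C_N$ is the normalizing constant. The shift satisfies
\begin{equation}\label{eq:abel}
\mathsf e_{N,j}\equiv-\sum_sc_{s,N}\,\Re\int^{p_s}\omega_j\pmod 1 .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:mean}
Let $P$ be regular. For all $x\in L$ outside a finite set, and all vertices $y_N$ with $y_N/N\to x$,
\[
\E\,h(y_N)=h_N^*(y_N)+\sum_{j=1}^g\E[Y_j]\,f_j(\zeta(x))+o(1).
\]
\end{theorem}

The next statement supplies an open set of examples for every $g$, with holes in general position.

\begin{prop}\label{prop:ex}
Fix distinct points sufficiently close to the center of a regular hexagon, and attach to each an orientation and a relative size of a triangle. For small $\varepsilon>0$, remove triangles with approximately these centers and $\varepsilon$ times these sizes from a nearly regular hexagon, in such a way that $\sum_sc_s=0$. The resulting polygon is regular. Moreover, every regular polygon with integer vertices is tileable.
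\end{prop}

Section~\ref{sec:prelim} collects facts about monomers, pockets and theta functions. Section~\ref{sec:approx} constructs the approximate solutions and bounds their errors. Section~\ref{sec:mean} computes the mean height and proves the two theorems, and Section~\ref{sec:ex} proves the proposition.

\section{Preliminaries}\label{sec:prelim}
\subsection{The Kasteleyn matrix and monomers}
We tilt the uniform measure by $e^{\lambda\cdot Z}$, with $\lambda\in\R^g$. All estimates are locally uniform in $\lambda$. The Kasteleyn matrix $K(w,b)$ equals $1$ on edges, except that it is $(-1)^{q_j}e^{\pm\lambda_j}$ on those crossing the $j$-th cut. With $G=K^{-1}$, an edge has probability $K(w,b)G(b,w)$ \cite{Ken}. We always work in a local gauge in which $K=1$. Functions then become multivalued, and changes of gauge cost bounded factors.

Let $m(b,w)$ be the partition function with $b$ and $w$ removed, divided by the full partition function. Expanding the cofactor gives $|G|\le m$.

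\begin{lem}\label{lem:mono}
\begin{enumerate}
\item[(a)] If $b'\sim w'$, then $m(b,w')\,m(b',w)\le C\,m(b,w)$.
\item[(b)] If $b'\sim w$, then $m(b,w)\le\delta_{bb'}+\sum_{w'\sim b',\,w'\ne w}m(b,w')$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) This is clear if $b=b'$ or $w=w'$. Otherwise, superpose a matching missing $b,w'$ and a matching missing $b',w$. The alternating path from $b$ ends at $w'$ or at $b'$. Exchange the two matchings along it, and add the edge $b'w'$ to the one that now misses both $b'$ and $w'$. This produces a perfect matching and a matching missing $b,w$, and the map is at most two-to-one.

(b) If $b'\ne b$, move the dimer covering $b'$ onto $w$. If $b'=b$, then $m(b,w)$ is a probability.
\end{proof}

The map $x\mapsto-x$ exchanges the two colors, and exchanges upper and lower sides. So each estimate below has a \emph{mirror} version.

We write $F\lesssim e^{NV}$ if $\limsup N^{-1}\log|F_N(\xi_N)|\le V(x)$ for every sequence of triangles with $\xi_N/N\to x$. Functions on $P$ are evaluated at a triangle $\xi$ through $\xi/N$.

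\subsection{The action in the pockets}
Put
\[
S_x=x_2\log z+x_3\log(1+z)-\int\eta,\qquad U(x)=\Re S_x(\zeta(x))\quad(x\in\overline L).
\]
Then $dS_x$ vanishes at $\zeta(x)$. The function $U$ is continuous, and it is single-valued because the periods of $\eta$ are imaginary.

A pocket between sides of directions $2$ and $3$ has \emph{type} $1$. The other two types are obtained by permuting indices. Consider a pocket of type $1$, with its corner moved to the origin. Its arc is parametrized by $q=-z\in[0,1]$, and
\[
\frac d{dq}\Re S_x=\frac{T_x(q)}{q(1-q)},\qquad T_x(q)=x_2(1-q)-x_3q-Q(q),
\]
where $Q$ is analytic and $Q(0)=Q(1)=0$.

The arc is given by $T_x=T_x'=0$, so along it $(\dot x_2,\dot x_3)=-Q''(q)\,(q,1-q)$. By (R3), $T_x$ has at most three zeros in $[0,1]$, counted with multiplicity. They are simple when $x$ is off the arc. On the closed pocket define
\begin{align*}
U^+(x)&=\min\{\Re S_x(q):T_x(q)=0,\ T_x'(q)\le0\},\\
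U^-(x)&=\max\{\Re S_x(q):T_x(q)=0,\ T_x'(q)\ge0\},
\end{align*}
where $q\in[0,1]$, $\min\emptyset=\infty$ and $\max\emptyset=-\infty$. On $L$ put $U^\pm=U$. The mirror map replaces $U^\pm$ by $-U^\mp$.

Call a path \emph{increasing} if $\dot x_2,\dot x_3\ge0$, and let $I(\dot x)=\min_q\big(-\dot x_2\log q-\dot x_3\log(1-q)\big)$. This is the entropy of increasing lattice paths.

\begin{lem}\label{lem:pocket}
\begin{enumerate}
\item[(a)] $U^+$ is lower semicontinuous and $U^-$ is upper semicontinuous. At points of $\overline L$ both are continuous and equal $U$. Elsewhere $U^-<U^+$.
\item[(b)] If $s$ is an upper side, then $U^-\ge U(x_s)$ on $s$, and no nonconstant increasing path in the pocket starts at $x_s$.
\item[(c)] Along an increasing Lipschitz path in the closed pocket that avoids the arc, $U^+(x(1))\le U^+(x(0))-\int_0^1I(\dot x)\,dt$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The function $\Re S_x(q)$ is continuous on $\{T_x(q)=0\}$, because $x_2=O(q)$ and $x_3=O(1-q)$ there. This gives semicontinuity. Among at most three critical points, every local maximum is adjacent to every local minimum. This gives the strict inequality off the arc and the value $U$ on it.

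When $x$ moves from the arc into the pocket, the multiple zero splits into real zeros, since a nonreal zero would put $x$ in $L$. These zeros remain in $[0,1]$, because a zero can cross $0$ or $1$ only when $x$ crosses the line of a side. This gives continuity.

(b) Let $s\subset\{x_2=0\}$. Since $s$ is upper, $Q''(0)>0$. So the arc and the pocket leave $x_s$ toward smaller $x_2$ and $x_3$. For $x$ in the pocket and on $s$, we have $T_x(0)=0$, $T'_x(0)\ge0$ and $\Re S_x(0)=U(x_s)$.

(c) Follow the zero $q$ that attains $U^+(x(0))$. It stays simple, and $\dot q=(\dot x_2(1-q)-\dot x_3q)/|T'_x(q)|$, so it cannot leave $[0,1]$. Its critical value has derivative $\dot x_2\log q+\dot x_3\log(1-q)\le-I(\dot x)$.
\end{proof}

\subsection{The Szeg\H{o} kernel}
Define the multivalued half-differentials
\begin{align*}
\Omega_b&=z^{b_2-1/2}(-1-z)^{b_3-1/2}\,e^{-\int\eta_N}\sqrt{dz},\\
\Omega_w^*&=z^{-w_2-1/2}(-1-z)^{-w_3-1/2}\,e^{\int\eta_N}\sqrt{dz}.
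\end{align*}
They satisfy $\sum_i\Omega_{w+v_i}=0$ and $\sum_i\Omega^*_{b-v_i}=0$. Their orders at $p_s$ are the integers
\begin{equation}\label{eq:orders}
b_{i(s)}-c_{s,N}-\tfrac12\qquad\text{and}\qquad c_{s,N}-w_{i(s)}-\tfrac12 .
\end{equation}
With $u=(1,z,-1-z)$, we have $\Omega_b\Omega_w^*=u^{b-w}(u_1du_2-u_2du_1)/(u_1u_2u_3)$. So the three indices play symmetric roles.

Consider half-differentials $\alpha(\zeta)\sqrt{d\zeta}$ on $\Sigma_+$, where $\alpha(\zeta)$ is multiplied by $e^{\pm\lambda_j}$ around $A_j$, with the signs that match $K$. Call $\alpha$ real on a boundary circle if $\Omega_b\alpha$ is a real differential there. Reflection then defines a real line bundle $\cL$ of degree $g-1$ on $\Sigma$.

The inverse multipliers and $\Omega^*_w$ define $\cL^*$ in the same way. The product of sections of $\cL$ and $\cL^*$ is a differential. We call local holomorphic sections \emph{amplitudes}. These objects depend on $N$ only through parameters in a compact set.

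\begin{lem}\label{lem:szego}
We have $H^0(\cL)=H^1(\cL)=0$. So there is a unique kernel $k(\zeta,\zeta')$, a section of $\cL$ in $\zeta$, whose only pole is
\[
k=\Big(\frac1{z-z'}+\frac{r}{dz}(\zeta')+O(z-z')\Big)\sqrt{dz}\sqrt{dz'} .
\]
The section $k(\cdot,p_s)$ has no zero in $\Sigma_+$. The differential $r$ is holomorphic, and
\begin{equation}\label{eq:r}
\frac1\pi\Im\int_{A_0}^\zeta r=\sum_j\bar y_jf_j(\zeta).
\end{equation}
Here $\bar y$ is the mean of the law on $\Z^g-\chi_N$ proportional to $\exp(-\pi y\cdot\tau y+\sum_j\pm\lambda_jy_j)$, and $\chi_N\in\R^g$ does not depend on $\lambda$.
\end{lem}
\begin{proof}
Around a boundary circle, $\alpha(\zeta)$ gains a positive factor while $\sqrt{d\zeta}$ changes sign. So a real section has an odd number of zeros and poles on each of the $g+1$ circles. As the degree is $g-1$, there is no nonzero holomorphic section, and Riemann--Roch gives $H^1=0$. The real section $k(\cdot,p_s)$ has $g$ zeros in all, and one must lie on each circle not containing $p_s$.

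Let $B_j$ run from $A_0$ to $A_j$ in $\Sigma_+$ and return by reflection. The period matrix is then $\i\tau^{-1}$, as in \cite{Nic}. By \cite[Chapter II]{Fay},
\[
k=\frac{\theta[a;\chi_N](\int_{\zeta'}^\zeta\omega)}{\theta[a;\chi_N](0)\,E(\zeta,\zeta')},
\]
where $E$ is the prime form. The $B$-multipliers of $\cL$ are unimodular and independent of $\lambda$, so $\chi_N$ is real and independent of $\lambda$. Also $2\pi\i a_j=\pm\lambda_j+\pi\i n_j$ with $n_j\in\{0,1\}$. Poisson summation gives
\[
\theta[a;\chi_N](0)=C\sum_{n\in\Z^g}\exp\big(-\pi(n-\chi_N)\cdot\tau(n-\chi_N)+2\pi\i\,a\cdot n\big).
\]
If $n_j=1$, this real sum changes sign when $(\pm\lambda_i)_i$ is shifted by $2\pi$ times the $j$-th column of $\tau$. Since $H^0=0$, it never vanishes. Hence all $n_j=0$.

Finally $r=\sum_i\partial_i\log\theta[a;\chi_N](0)\,\omega_i$. Differentiating the theta series gives
\[
\oint_{B_j}r=\partial_{a_j}\log\theta[a;\chi_N](0)-2\pi\i\chi_{N,j}=2\pi\i\,\bar y_j,
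\]
which is \eqref{eq:r}.
\end{proof}

\section{Approximate solutions}\label{sec:approx}
\subsection{Contour integrals}
For fixed contours, the functions
\[
\psi[\alpha](b)=\frac1{2\pi\i}\int_\Gamma\Omega_b\,\alpha,\qquad
\varphi[\alpha^*](w)=\frac1{2\pi\i}\int_{\Gamma'}\Omega_w^*\,\alpha^*
\]
solve $K\psi=0$ and $K^T\varphi=0$ exactly. Call $x\in L$ \emph{ramified} if $dz$ vanishes at $\zeta(x)$. We attach contours to every other point of $\overline L$.

For $x\in L$, let $\gamma$ and $\gamma'$ be short arcs of steepest descent and ascent of $\Re S_x$ through $\zeta(x)$, with $\gamma'$ crossing $\gamma$ from left to right. Put $\Gamma=\gamma-\bar\gamma$ and $\Gamma'=\gamma'-\bar\gamma'$, where the bar denotes reflection. For $x=b/N$, the saddle point method gives
\begin{equation}\label{eq:saddle}
\int_\gamma\Omega_b\alpha\sim N^{-1/2}e^{NS_x(\zeta(x))}\sum_{j\ge0}N^{-j}(\mathcal D_j\alpha)(x).
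\end{equation}
Here $\mathcal D_0$ is multiplication by a nonvanishing holomorphic factor times $\sqrt J$, with $J=-z'/S_x''$, and the primes denote $\zeta$-derivatives.

Differentiating $S_x'(\zeta(x))=0$ gives
\[
S_x''\,d\zeta+z'\Big(\frac{dx_2}z+\frac{dx_3}{1+z}\Big)=0,\qquad\text{so}\qquad J=z\,\frac{\partial\zeta}{\partial x_2}.
\]
Thus $J$ is smooth and nonzero on all of $L$, including the ramified points. Its winding numbers are even, because the diffeomorphism $\zeta(x)$ takes simple closed curves to simple closed curves.

We fix a single-valued $\sqrt J$, which orients $\gamma$ given the branch of $\sqrt{dz}$. Since $e^{-\int\eta_N}$ gains the factor $(-1)^{q_j}$ around the $j$-th hole, $\psi[\alpha]$ has the monodromy required by $K$.

For $x\in\partial L$, the function $S_x-S_x(\zeta(x))$ takes one of the following forms in a real local coordinate $t$. In each case $\Gamma$ is a short contour, symmetric under reflection.
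\begin{itemize}
\item $t^3$ (a \emph{fold}). The contour joins the valleys $\arg t=\pm\pi/3$.
\item $-t^4$ (a cusp), or $t^2$ (tangency with a lower side). The contour is a segment of the imaginary axis.
\item $t^4$ (a cusp). The contour is $\gamma-\bar\gamma$, where $\gamma$ joins the valleys $\arg t=\pi/4$ and $3\pi/4$.
\item $-t^2$ (tangency with an upper side). The contour is a small circle around $p_s$.
\end{itemize}
The contour $\Gamma'$ is obtained in the same way from $-S_x$. These are the classical contours of the Airy, Pearcey and Hermite integrals. By \eqref{eq:orders}, in the last case $\psi[\alpha]$ vanishes beyond the side. So the boundary conditions hold exactly.

\begin{lem}\label{lem:contours}
The contour $\Gamma$ attached to $x_0$ can be oriented so that the following hold for $x$ near $x_0$.
\begin{enumerate}
\item[(a)] If $x\in L$ or $x$ is a fold, then $\Gamma$ is homologous to the contour attached to $x$, modulo a chain on which $\Re S_x<U(x)$.
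\item[(b)] If $x$ is in a pocket, then $\psi[\alpha]\lesssim e^{NU^-}$ at $x$.
\end{enumerate}
\end{lem}
\begin{proof}
This is clear for $x_0\in L$. For $x_0\in\partial L$, push $\Gamma$ down the gradient flow of $\Re S_x$ in a small disc. Modulo the valleys, it becomes a sum of descent curves of critical points. Each is counted with the intersection number of $\Gamma$ and the corresponding ascent curve. Real local maxima are never counted, because by symmetry the intersections in the two half-discs cancel.

If $x\in L$, the ascent curve through $\zeta(x)$ separates the two ends of the upper half of $\Gamma$. So $\zeta(x)$ and its reflection are counted once each. A real local minimum occurs only in the case $t^4$, and then $\Gamma$ does not meet its ascent curve, which is real. We orient $\Gamma$ to agree with $\gamma$.

If $x$ is in a pocket, all the critical points are real and only local minima are counted. This gives (b). On an upper side, one shrinks the circle to $p_s$ and uses Lemma~\ref{lem:pocket}(b).

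If $x$ is a fold, we obtain its own contour. In the case $t^4$ we also obtain the descent curve of the remaining local minimum, which lies strictly lower. The orientations agree because they agree at nearby points of $L$.
\end{proof}

\subsection{Corrections at the ramified points}
The operators $\mathcal D_j$ with $j\ge1$ are singular at the ramified points. Consider a formal series $\alpha=\sum_jN^{-j}\alpha_j$ of amplitudes on a punctured neighborhood of a zero of $dz$ in $\Sigma_+$. Call it \emph{smooth} if every coefficient of its expansion \eqref{eq:saddle} extends smoothly across the ramified point. At the reflected zero, apply this definition to the reflected series.

\begin{lem}\label{lem:formal}
Suppose $dz(\zeta')\ne0$. There is a unique formal series $k_N(\cdot,\zeta')=k+N^{-1}k_1+\cdots$ which is smooth at the zeros of $dz$, and whose terms $k_j$, $j\ge1$, are holomorphic everywhere else. A smooth series with no other singularity vanishes.
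\end{lem}
\begin{proof}
The equation $K\big(e^{NS_x(\zeta(x))}\sum_jN^{-j}a_j\big)=0$ is a hierarchy of equations $\mathcal Ta_j=(\text{terms in }a_0,\dots,a_{j-1})$. The first-order operator $\mathcal T$ has principal part $z\partial_{x_2}-(1+z)\partial_{x_3}$, which is a nonzero multiple of $\partial/\partial\bar\zeta$. So each equation is solvable on a disc, including a disc around a ramified point.

The expansions \eqref{eq:saddle} solve the hierarchy. Hence the kernel of $\mathcal T$ consists exactly of the functions $\mathcal D_0\beta$ with $\beta$ holomorphic.

Suppose $k,\dots,k_{j-1}$ have been found, so that $a_0,\dots,a_{j-1}$ are smooth. Choose a smooth solution $a_j$ on each disc. On the punctured disc, it differs from the $j$-th coefficient produced by $k,\dots,k_{j-1}$ by some $\mathcal D_0\beta$. Since $H^1(\cL)=0$, there is a global section $k_j$ with the singular parts of these $\beta$. This is the induction step.

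For uniqueness, the first nonzero term of a smooth series with no other singularity is a global holomorphic section, and $H^0(\cL)=0$.
\end{proof}

For a side $s$ of direction $2$, the function $z$ is a local coordinate at $p_s$. Trivialize the bundles there so that real sections are real. Let $\alpha_s=k_N(\cdot,p_s)$, which has polar part $\sqrt{dz}/z$. Let $\alpha_s^*$ be the analogous series for $\cL^*$, with polar part $-\sqrt{dz}/z$. Both are real, by uniqueness. From now on they are truncated at order $M=7$.

\subsection{Sources on the sides}
Let $R_s$ be the row of triangles outside $P_N$ that share an edge with the side $s$. At $p_s$, write $\Omega_b=A(b)\sqrt{dz}$ and $\Omega_w^*=A^*(w)\sqrt{dz}$ whenever the order \eqref{eq:orders} is zero. The coefficients alternate in sign along the row, and
\begin{equation}\label{eq:AA}
A(b)A^*(b-v_2)=-1,\qquad |A|=e^{N(U(x_s)+o(1))}.
\end{equation}
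Let $b_s\in R_s$ (if $s$ is upper) or $w_s\in R_s$ (if $s$ is lower) be a triangle closest to $Nx_s$. Define
\begin{align*}
s\text{ upper:}&&\sigma_s(w)&=-\sum_{b'\in R_s,\,b'\sim w}A(b'),&\sigma_s^*&=\frac{\delta_{b_s+D}}{A(b_s)};\\
s\text{ lower:}&&\sigma_s^*(b)&=-\sum_{w'\in R_s,\,w'\sim b}A^*(w'),&\sigma_s&=-\frac{\delta_{w_s-D}}{A^*(w_s)}.
\end{align*}

We claim that near $x_s$,
\begin{equation}\label{eq:source}
K\psi[\alpha_s]=\sigma_s,\qquad K^T\varphi[\alpha_s^*]=\sigma_s^* .
\end{equation}
Let $s$ be upper. Changing the branch of $\sqrt{dz}$ reverses both contours, so we may assume that $\Gamma$ is counterclockwise. Then $\Gamma'$ points upward. The residue theorem gives $\psi[\alpha_s]=A$ on $R_s$, which proves the first identity.

The integrand of $\varphi[\alpha_s^*](w)$ has a pole only for $w\in R_s-v_2$, with residue $-A^*(w)$. Let $\Gamma'$ pass on the side $z>0$ if $w_3\ge(b_s)_3$, and on the side $z<0$ otherwise. By the proof of Lemma~\ref{lem:pocket}(b), these are the sides on which the saddle points lie in the two adjacent pockets. So Lemma~\ref{lem:contours} still applies.

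In $K^T\varphi$ the residues cancel in pairs, except at $b_s+D$. There they leave $-A^*(b_s-v_2)=1/A(b_s)$, which proves the second identity. If $s$ is lower, then $\Gamma$ points upward, $\Gamma'$ is clockwise, and the same computation gives \eqref{eq:source}.

Cover $\overline L$ by finitely many neighborhoods from Lemma~\ref{lem:contours} and by small discs around the ramified points. Arrange that each cusp and each tangency point lies in the closure of only one of these sets. In the discs, use the truncated smooth expansion \eqref{eq:saddle} together with its complex conjugate. Patch the local solutions with smooth cutoffs whose sum is $1$ near $\overline L$. This defines real functions $\psi_s$ and $\varphi_s$ on all of $P_N$.

Let $\sigma_s^\circ$ be the restriction of $\sigma_s$ to a small macroscopic neighborhood of $x_s$, and put
\[
\cE=|K\psi_s-\sigma_s^\circ|+|\sigma_s-\sigma_s^\circ| .
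\]
Define $\sigma_s^{*\circ}$ and $\cE^*$ from $\varphi_s$ in the same way.

\begin{lem}\label{lem:quasi}
\begin{enumerate}
\item[(a)] $\cE$ vanishes near all tangency points, and $|\sigma_s^\circ|+\cE\lesssim e^{NU^-}$.
\item[(b)] There are $\delta>0$ and a compact $\cK_0\subset L$ such that $\cE\le CN^{-M}e^{NU}$ on $N\cK_0$ and $\cE\lesssim e^{N(U^+-\delta)}$ elsewhere.
\item[(c)] On each compact subset of $L$, $\max_{b\sim w}|\psi_s(b)|\ge C^{-1}N^{-1/2}e^{NU(w)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from \eqref{eq:source}, \eqref{eq:AA}, Lemma~\ref{lem:contours}(b) and Lemma~\ref{lem:pocket}(b).

For (b), truncation produces the polynomial error in the discs around the ramified points. At any other point of $\overline L$, the error is a combination of differences of local solutions. Its exponential rate is less than $U$, by Lemma~\ref{lem:contours}(a). Off $\overline L$ the rate is at most $U^-<U^+$. Semicontinuity and compactness give a uniform $\delta$.

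For (c), the three values are $\Im(u_i\Xi)+O(|\Xi|/N)$, $i=1,2,3$, for some complex number $\Xi$. We have $|\Xi|\asymp N^{-1/2}e^{NU}$, since $k(\cdot,p_s)$ has no zero in $\Sigma_+$. Also $u_2/u_1=z$ is not real.
\end{proof}

\subsection{Error bounds}
We first show that bounds in the liquid region extend to the rest of the polygon.

\begin{lem}\label{lem:prop}
Let $\kappa>0$, and let $F\subset P$ be a compact set containing no tangency point. There is a compact $\cK\subset L$ with the following property. Suppose that $0\le\rho\lesssim e^{-NU^+}$, and that $\nu=\sum_b\rho(b)m(b,\cdot)$ satisfies $\nu\le e^{-NU}$ on $N\cK$. Then $\nu\lesssim e^{N(\kappa-U^+)}$ on $F$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:mono}(b), for each $i$ with $w+v_i\in P_N$,
\begin{equation}\label{eq:rec}
\nu(w)\le\rho(w+v_i)+\sum_{j\ne i}\nu(w+v_i-v_j).
\end{equation}
Iterating with a fixed $i$ explores a $60^\circ$ cone with apex $w$.

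Let $x\in\partial L$, other than the tangency point of an upper side. One of the three closed cones at $x$ points strictly into $L$. For $w/N$ close to $x$, iterate \eqref{eq:rec} $\varepsilon N$ times in that cone. This costs a factor $2^{\varepsilon N}$ and ends in a compact subset of $L$. Take $\varepsilon$ small and use the continuity of $U^+$ at $x$. We obtain the required bound in a neighborhood of $x$. By compactness, a single $\cK$ serves for any compact set of such points, as well as for the part of $F\cap L$ outside their neighborhoods.

In a pocket of type $1$, iterate \eqref{eq:rec} with $i=1$ until a small neighborhood of the arc is reached. This bounds $\nu(w)$ by a sum over increasing lattice paths ending at $w$. Each path starts either at a source, with weight $\rho$, or near the arc, with weight $\nu$.

By Lemma~\ref{lem:pocket}(b), paths ending in $F$ stay away from the tangency points of upper sides. So the starting weight is always $\lesssim e^{N(\kappa-U^+)}$. Counting lattice paths with a given coarse trajectory, the exponential rate of the sum is at most
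\[
\sup\Big(\kappa-U^+(x(0))+\int_0^1I(\dot x)\,dt\Big).
\]
The supremum runs over increasing Lipschitz paths that avoid the arc and end at the point in question. Lemma~\ref{lem:pocket}(c) concludes the proof.
\end{proof}

Take $\kappa=\delta/2$, let $F$ contain the rescaled support of $\cE$, and choose $\cK\supset\cK_0$. Under the hypotheses of Lemma~\ref{lem:prop}, Lemma~\ref{lem:quasi}(b) gives
\begin{equation}\label{eq:pair}
\sum_w\nu(w)\cE(w)\le CN^{2-M}.
\end{equation}

\begin{prop}\label{prop:stab}
For all adjacent $b\sim w$ in $P_N$,
\[
\big|(G\sigma_s)(b)\,(\sigma_s^*G)(w)-\psi_s(b)\varphi_s(w)\big|\le CN^{4-M}.
\]
Moreover, $m(b,w)\le CN^2e^{N(U(b)-U(w))}$ for all $b,w$ in a compact subset of $L$.
\end{prop}
\begin{proof}
Write $(mF)(b)=\sum_wm(b,w)F(w)$ and $(Fm)(w)=\sum_bF(b)m(b,w)$. Put $\mu=m|\sigma_s^\circ|$ and $\mu^*=|\sigma_s^{*\circ}|m$. Let $\cK\subset L$ be any sufficiently large compact set.

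\emph{Step 1: a lower bound on $\mu$.} Let $\mu_\varepsilon=m(|\sigma_s^\circ|+\varepsilon)$, which is strictly positive. Define
\[
\Lambda=\max_{w\in N\cK}\frac{e^{NU(w)}}{\max_{b'\sim w}\mu_\varepsilon(b')}<\infty .
\]
Lemma~\ref{lem:mono}(a) gives $m(b,w)\mu_\varepsilon(b')\le C\mu_\varepsilon(b)$ for $b'\sim w$. Therefore
\begin{equation}\label{eq:harnack}
m(b,w)\le C\Lambda\,\mu_\varepsilon(b)\,e^{-NU(w)}\qquad(w\in N\cK).
\end{equation}
For $b$ adjacent to $N\cK$, apply \eqref{eq:pair} with $\rho=\delta_b/(C\Lambda\mu_\varepsilon(b)+e^{NU(b)})$. This gives
\begin{equation}\label{eq:boot}
(m\cE)(b)\le CN^{2-M}\big(\Lambda\mu_\varepsilon(b)+e^{NU(b)}\big).
\end{equation}
Since $\psi_s=G(K\psi_s)$, we have $|\psi_s|\le\mu_\varepsilon+m\cE$. Apply this at the neighbors of the $w$ that attains $\Lambda$, and use Lemma~\ref{lem:quasi}(c). The result is
\[
C^{-1}N^{-1/2}\le\Lambda^{-1}+CN^{2-M}.
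\]
Hence $\Lambda\le CN^{1/2}$, uniformly in $\varepsilon$, and we let $\varepsilon\to0$. The mirror bound holds for $\mu^*$.

\emph{Step 2: an upper bound on $\mu$.} Suppose $s$ is upper, the other case being its mirror. The source $\sigma_s^\circ$ is carried by the white triangles $b'-v_2$ with $b'\in R_s$. Each of them has only two neighbors, one of which is $b'+D$. By the mirror of Lemma~\ref{lem:mono}(b), for $w\in N\cK$ the value $m(b'+D,w)$ does not depend on $b'$.

Lemma~\ref{lem:mono}(a) now gives $\mu(b)\mu^*(w)\le CNm(b,w)\le CN$ for $b\sim w$. Together with Step 1, applied on a larger compact set, this yields
\[
\mu\le CN^{3/2}e^{NU},\qquad \mu^*\le CN^{3/2}e^{-NU}\qquad\text{on }N\cK .
\]
The bound on $m$ follows from \eqref{eq:harnack}.

\emph{Step 3.} Let $\nu^*=(|\sigma_s^{*\circ}|+\cE^*)m$. It dominates both $|\sigma_s^*G|$ and $|\varphi_s|$. By Step 2 and the mirror of \eqref{eq:boot}, $\nu^*\le CN^{3/2}e^{-NU}$ on $N\cK$. Its source is $\lesssim e^{-NU^+}$, by the mirror of Lemma~\ref{lem:quasi}(a).

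For $b\sim w$, Lemma~\ref{lem:mono}(a) and \eqref{eq:pair} give
\[
|G\sigma_s-\psi_s|(b)\,\nu^*(w)\le(m\cE)(b)\,\nu^*(w)\le C\sum_{w'}\nu^*(w')\cE(w')\le CN^{4-M}.
\]
Adding the mirror estimate proves the proposition.
\end{proof}

\begin{lem}\label{lem:frozen}
In a pocket of type $i$, at a positive macroscopic distance from $\overline L$, edges of the other two types have exponentially small probability.
\end{lem}
\begin{proof}
Let $i=1$, let $w=b-v_j$ with $j\ne1$, and suppose $b/N\to x\notin\overline L$. Fix $\kappa>0$ and a compact $\cK\subset L$. Proposition~\ref{prop:stab} and the mirror of Lemma~\ref{lem:prop} give
\[
m(b,w')\le e^{N(2\kappa+U^-(x)-U(w'))}\qquad(w'\in N\cK)
\]
for large $N$. Now run the proof of Lemma~\ref{lem:prop} for $\nu=m(b,\cdot)$, starting from $w$. The source $b$ is never met. Indeed, the recursion in the pocket only decreases $x_2$ and $x_3$, and the cones at $\partial L$ can be taken small. So $m(b,w)\lesssim e^{N(3\kappa+U^--U^+)}$ at $x$, and $U^-(x)<U^+(x)$.
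\end{proof}

\section{Computing the mean height}\label{sec:mean}
\subsection{A translation identity}
\begin{lem}\label{lem:transl}
For $b$ and $w$ at a macroscopic distance from $\partial P_N$,
\[
G(b+D,w+D)-G(b,w)=\sum_{s:\,i(s)=2}(G\sigma_s)(b)\,(\sigma_s^*G)(w+D).
\]
\end{lem}
\begin{proof}
Extend $F=G(\cdot,w+D)$ by zero outside $P_N$. Restrict $F(\cdot+D)$ to $P_N$, and apply $K$ and then $G$. This shows that the left side equals
\[
\sum_{\substack{w'\notin P_N\\ w'-D\in P_N}}G(b,w'-D)\sum_{b'\sim w'}F(b')\;-\;\sum_{b'\notin P_N}F(b'+D)\sum_{\substack{w'\in P_N\\ w'\sim b'}}G(b,w').
\]
Translation by $D$ increases $x_1$, decreases $x_2$ and preserves $x_3$. At each corner, either an upper and a lower side meet at $120^\circ$, or two sides of the same kind meet at $300^\circ$. It follows that the nonzero terms of the second sum come from the rows $R_s$ of the upper sides of direction $2$. Those of the first sum come from the rows of the lower sides of direction $2$.

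For $b'$ in the row of an upper side, consecutive triangles $b'+D$ are the only two neighbors of a white triangle. So $F(b'+D)$ alternates in sign, and it equals $A(b')(\sigma_s^*G)(w+D)$. The contribution of this row is therefore the stated product. For a lower side, we similarly have $G(b,w'-D)=-A^*(w')(G\sigma_s)(b)$, with the same conclusion.
\end{proof}

\subsection{A flux formula}
Let $\ell$ be a path in $\overline L$ that avoids ramified points, cusps and tangency points, and meets $\partial L$ at most at its ends, transversally. Approximate $N\ell$ by a lattice path from $y$ to $y'$. At an end on $\partial L$, prolong it a small macroscopic distance into the pocket.

The \emph{flux} of $\psi,\varphi$ is the sum of $\pm\psi(b)\varphi(w)$ over the edges crossed. The sign is $+$ for steps $v_2-v_3$, $v_3-v_1$ and $D$. Put
\[
\Phi_y=y_2\log z+y_3\log(-1-z)-\int\eta_N .
\]
Writing amplitudes in the coordinate $z$, define
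\[
H(y)=\frac1{(2\pi\i)^2}\int_\Gamma\int_{\Gamma'}e^{\Phi_y(\zeta)-\Phi_y(\zeta')}\,\frac{\alpha(z)\alpha^*(z')}{z'-z}\,dz'\,dz .
\]

\begin{lem}\label{lem:flux}
Let $\alpha,\alpha^*$ be real, polynomially bounded amplitudes near $\zeta(\ell)$ and its reflection. Up to an exponentially small error, the flux of $\psi[\alpha],\varphi[\alpha^*]$ equals
\[
H(y')-H(y)+\frac1\pi\Im\int_{\zeta(\ell)}\alpha\alpha^* .
\]
At an end in $L$, the contours defining $H$ cross at the saddle points. At an end in a pocket, $H$ is replaced by $0$.

For a closed path $\ell$ and complex amplitudes integrated over $\gamma,\gamma'$ alone, the flux equals $\frac1{2\pi\i}\oint\alpha\alpha^*$, with the same error.
\end{lem}
\begin{proof}
Fix the contours. For the step $D$, the integrand of $H$ is multiplied by $z'/z$. So $H(y+D)-H(y)$ has the kernel $1/z$ in place of $1/(z'-z)$, and this is exactly $\psi(b)\varphi(w)$ for the edge crossed. The other two steps are checked in the same way.

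Deform the contours so that their crossing point moves from $z_0$ to $z_1$. By the residue theorem and our rule for orienting $\gamma'$, the value of $H$ changes by $-\frac1{2\pi\i}\int_{z_0}^{z_1}\alpha\alpha^*$. The reflected crossing contributes the complex conjugate. Moving the ends of the contours within the valleys and hills causes exponentially small changes.

So along $\ell$ the flux telescopes, and each change of contours contributes the next piece of the integral. At a fold, the Airy contours $\Gamma$ and $\Gamma'$ are disjoint. On the liquid side their two crossings are created together on the real line. On the pocket side, $H\lesssim e^{N(U^--U^+)}$ is exponentially small.
\end{proof}

\begin{lem}\label{lem:res}
Uniformly for $\zeta,\zeta'$ near $\zeta(\ell)$,
\[
\sum_{s:\,i(s)=2}\alpha_s(\zeta)\,z'\alpha_s^*(\zeta')=\Big(\frac{z'}z-1\Big)k_N(\zeta,\zeta')+O(N^{-M}).
\]
\end{lem}
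\begin{proof}
Dividing an amplitude by $z$ translates the solution by $D$, so it preserves smoothness. Hence $(1/z-1/z')k_N(\cdot,\zeta')$ is smooth, and its only other singularities are simple poles at the zeros of $z$. By Lemma~\ref{lem:formal}, it equals $\sum_s\alpha_s\,k_N(p_s,\zeta')$.

It remains to show that $k_N(p_s,\zeta')=\alpha_s^*(\zeta')+O(N^{-M})$. Truncate the series at order $M+2$, and consider a small loop around a ramified point. The functions with amplitudes $k_N(\cdot,\zeta')$ and $\alpha_s^*$ extend inside the loop as approximate solutions. So their flux across it is $O(N^{-M})$.

By Lemma~\ref{lem:flux}, the differential $k_N(\cdot,\zeta')\alpha_s^*$ therefore has periods $O(N^{-M})$ around the zeros of $dz$. Its other residues are $\alpha_s^*(\zeta')$ and $-k_N(p_s,\zeta')$. The residue theorem gives the claim.
\end{proof}

\begin{prop}\label{prop:diff}
For an edge $(w,b)$ of any type along $\ell$,
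\[
G(b+D,w+D)-G(b,w)=\sum_\iota\psi[\beta_\iota](b)\,\varphi[\beta_\iota^*](w)+O(N^{4-M}).
\]
The sum has a bounded number of terms, and the real amplitudes satisfy
\[
\sum_\iota\beta_\iota(\zeta)\beta_\iota^*(\zeta')=(z'/z-1)k_N(\zeta,\zeta')+O(N^{-M}).
\]
\end{prop}
\begin{proof}
For an edge of type $1$, the triangle $b$ is adjacent to $w+D$. Combine Lemma~\ref{lem:transl}, Proposition~\ref{prop:stab} and Lemma~\ref{lem:res}, noting that $\Omega^*_{w+D}=z\,\Omega^*_w$.

For type $2$, interchange the indices $1$ and $2$. This replaces $z$ by $1/z$, $D$ by $-D$, and $\Sigma_+$ by its reflection. The product $\Omega_b\Omega^*_w$ and the crossing of the contours both change sign, and $k_N$ is unchanged. So we obtain the same formula.

Type $3$ follows from $\sum_iG(w+v_i,w)=1$ and $\sum_i\Omega_{w+v_i}=0$.
\end{proof}

\subsection{Completing the proof}
Let $\ell$ be a segment parallel to $D$, satisfying the conditions above, which starts at a fold. It ends at another fold or at a point of $L$. Let $y_n$, $a\le n\le a'$, be the vertices of the lattice path, where $(y_n)_1=n$. Let $p_n$ be the probability of the edge $(w_n,b_n)$ crossed between $y_n$ and $y_{n+1}$. Summation by parts gives
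\begin{equation}\label{eq:sbp}
\sum_{n=a}^{a'-1}p_n=(a'-a)p_a-\sum_{n=a}^{a'-1}(n+1-a')(p_{n+1}-p_n).
\end{equation}

Put $\Phi=\Phi_{y_{a'}}$. Then $\Omega_{b_n}=z^{-(n+1-a')}e^\Phi\sqrt{dz}$. Integrating by parts, up to exponentially small terms,
\[
(n+1-a')\,\psi[\beta](b_n)=\psi[\hat\beta](b_n),\qquad\hat\beta=e^{-\Phi}\partial_z(ze^\Phi\beta).
\]
By Proposition~\ref{prop:diff}, the last sum in \eqref{eq:sbp} is therefore a sum of fluxes, with error $O(N^{6-M})=o(1)$. Their total kernel is
\begin{equation}\label{eq:kernel}
\sum_\iota\hat\beta_\iota(z)\beta_\iota^*(z')=-e^{-\Phi}\partial_z\big(e^\Phi(z-z')k_N\big)+O(N^{1-M}).
\end{equation}
On the diagonal, \eqref{eq:kernel} is the differential $-d\Phi-r+O(1/N)$.

Suppose that $\ell$ ends in $L$. We show that $H(y_{a'})=o(1)$. Near the diagonal, \eqref{eq:kernel} is $-N\partial_zS_x\,(1+O(z-z'))+O(1)$, where $x=y_{a'}/N$. Only the leading term at the two crossings can contribute. In Morse coordinates, the crossing in $\Sigma_+$ gives a real multiple of
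\[
\i\iint\frac{Nt}{t\pm\i t'}\,e^{-N(t^2+t'^2)/2}\,dt\,dt'=\i\pi .
\]
The reflected crossing gives the complex conjugate, so the two cancel. Lemma~\ref{lem:flux} now yields, in both cases,
\[
\E h(y_{a'})-\E h(y_a)=\sum_{n=a}^{a'-1}(p_n-1)=\frac1\pi\Im\int_{\zeta(\ell)}(d\Phi+r)-(a'-a)(1-p_a)+o(1).
\]

By Lemma~\ref{lem:frozen}, $1-p_a$ is exponentially close to the value of $\frac1\pi\arg z$ on the initial arc. So by \eqref{eq:hstar}, the terms not involving $r$ add up to $h^*_N(y_{a'})-h^*_N(y_a)+o(1)$. We have proved
\begin{equation}\label{eq:chord}
\E(h-h_N^*)\Big|_{y_a}^{y_{a'}}=\frac1\pi\Im\int_{\zeta(\ell)}r+o(1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:frozen}, inside a pocket $\E(h-h_N^*)$ is exponentially close to its value on the adjacent boundary component. A generic line parallel to $D$ through the $j$-th hole reaches the outer boundary after finitely many chords of $L$. Adding \eqref{eq:chord} over these chords and using \eqref{eq:r}, we get
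\begin{equation}\label{eq:final}
\E_\lambda Y=\bar y+o(1),
\end{equation}
locally uniformly in $\lambda$.

The left side of \eqref{eq:final} is the gradient of the convex function $\log\E\,e^{\lambda\cdot Y}$. So all the signs $\pm$ in Lemma~\ref{lem:szego} are $+$. Integrating in $\lambda$ gives
\[
\E\,e^{\lambda\cdot Y}=(1+o(1))\,\frac{\sum_{y\in\Z^g-\chi_N}e^{-\pi y\cdot\tau y+\lambda\cdot y}}{\sum_{y\in\Z^g-\chi_N}e^{-\pi y\cdot\tau y}} .
\]

Pass to a subsequence along which $\chi_N\to\chi$ and $\mathsf e_N\to\mathsf e$ modulo $\Z^g$. Then $Y$ converges in law to the distribution on $\Z^g-\chi$ proportional to $e^{-\pi y\cdot\tau y}$. But $Y$ takes values in $\Z^g-\mathsf e_N$, so $\chi\equiv\mathsf e$. For these lattice laws, weak convergence gives convergence in total variation. Every subsequence has a further subsequence of this kind, so the first claim follows.

For \eqref{eq:abel}, observe that \eqref{eq:hstar} gives $\mathsf e_{N,j}\equiv-\frac1{2\pi}\Im\oint_{B_j}\eta_N$. Push the circles $A_i$ slightly into $\Sigma_+$. Riemann's reciprocity law reads
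\[
\oint_{B_j}\eta_N-\sum_i(\i\tau^{-1})_{ij}\oint_{A_i}\eta_N=2\pi\i\sum_sc_{s,N}\int^{p_s}\omega_j .
\]
The periods of $\eta_N$ are imaginary, so the sum on the left is real. Taking imaginary parts proves \eqref{eq:abel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Take $\lambda=0$. Suppose that the line through $x$ parallel to $D$ avoids all ramified points, cusps and tangency points. Apply \eqref{eq:chord} to the segment from $\partial L$ to $x$, and use \eqref{eq:r} and \eqref{eq:final}. By cyclic symmetry we may also use the other two lattice directions. Only finitely many points lie on an exceptional line in all three directions.
\end{proof}

\section{Examples}\label{sec:ex}
\begin{proof}[Proof of Proposition~\ref{prop:ex}]
A hexagon with $\sum c_s=0$ has an inscribed ellipse \cite{CLP}. Its dual conic gives functions $z_0,X_0$ on the unit disc, each with two poles on the circle. Let $x_0(\zeta)$ be the corresponding map. At the center of the regular hexagon, $z_0=e^{2\pi\i/3}$.

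Remove discs with centers $\zeta_j$ and radii $\varepsilon_j=\varepsilon\rho_j$, and mark the points $\zeta_j+\varepsilon_je^{\i\vartheta_j}$. There are functions $z,X$ on the new domain which are real on its boundary, have the same principal parts on the unit circle as $z_0,X_0$, and have at most simple poles at the marked points. Indeed, their imaginary parts are combinations of Poisson kernels, and the $g$ free coefficients are fixed by the vanishing of $g$ periods. This linear system is diagonally dominant with off-diagonal entries of one sign, so $\Im z>0$. Normalize the real parts to agree with those of $z_0,X_0$ at a base point.

Let $\varepsilon\to0$. By normal families, $z\to z_0$ and $X\to X_0$ away from the $\zeta_j$. Put $\xi=(\zeta-\zeta_j)/\varepsilon_j$ and $z_j=z_0(\zeta_j)$. Choose a real point $y$ so that $W=X-y_2(1+z)-y_3z$ has no pole and zero mean on the $j$-th circle. Reflecting in this circle and expanding in Laurent series, we find $y\to x_0(\zeta_j)$ and
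\[
z\to\Re z_j+\i\,\Im z_j\,\frac{\xi+e^{\i\vartheta_j}}{\xi-e^{\i\vartheta_j}},\qquad \frac W{\varepsilon_j}\to\varkappa\xi+\frac{\bar\varkappa}\xi,
\]
where $\varkappa\ne0$ because $x_0$ is a diffeomorphism.

So the rescaled curve $(x(A_j)-y)/\varepsilon_j$ converges smoothly to the envelope of the lines $x_2(1+z)+x_3z=\varkappa\xi+\bar\varkappa/\xi$, $|\xi|=1$. Also, for $\eta=X\,dz/(z(1+z))$,
\[
\Re\oint_{A_j}\eta=4\pi\varepsilon_j\,\Im z_j\,\Re\frac{\varkappa e^{\i\vartheta_j}}{z_j(1+z_j)}+o(\varepsilon).
\]
The leading term has two simple zeros in $\vartheta_j$.

When $z_j=e^{2\pi\i/3}$, the envelope at these zeros has support function proportional to $\pm\cos3\theta$, up to translation, with extrema at the normals to the lattice lines. It is a deltoid enclosing a lattice triangle of one or the other orientation. It touches the midpoints of the sides, and its cusps face the corners. This arrangement persists for $z_j$ near $e^{2\pi\i/3}$ and small $\varepsilon$. The outer curve converges smoothly to the ellipse. This proves (R3) and the boundary part of (R2), and (R1) holds by construction.

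For real $x$, the function $x_2(1+z)+x_3z-X$ has $g+2$ zeros on $\Sigma$, where a cancelled pole counts as a zero. By parity, at least one lies on each inner circle. So at most one lies in $\Sigma_+$, and it is simple. None lies in $\Sigma_+$ if $x$ is on one of the boundary curves, where there is a multiple real zero. Hence $x(\zeta)$ is a diffeomorphism onto the region between the curves.

Consider the map that sends the hexagon and the parameters $\zeta_j,\rho_j,\vartheta_j$ to five of the outer side positions, the centers of the holes, their sizes divided by $\varepsilon$, and the real periods divided by $\varepsilon$. As $\varepsilon\to0$, it converges uniformly to a local homeomorphism. By Brouwer degree, the prescribed polygons are attained with all real periods equal to zero.

Finally, let $P$ be regular with integer vertices, and apply \eqref{eq:hstar} with $N=1$. The increments of this function define numbers in $[0,1]$ on the edges. They sum to $1$ around each triangle and vanish across $\partial P$. A bipartite graph with such a fractional matching has a perfect matching.
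\end{proof}

\begin{thebibliography}{ADPZ}
\bibitem[ARV]{ARV} A. Ahn, M. Russkikh, R. Van Peski, Lozenge tilings and the Gaussian free field on a cylinder, Comm. Math. Phys. 396 (2022).
\bibitem[ALW]{ALW} M. Aizenman, M. La\'inz Valc\'azar, S. Warzel, Pfaffian correlation functions of planar dimer covers, arXiv:1609.02824.
\bibitem[ADPZ]{ADPZ} K. Astala, E. Duse, I. Prause, X. Zhong, Dimer models and conformal structures, arXiv:2004.02599.
\bibitem[BN]{BN} T. Berggren, M. Nicoletti, Gaussian free field and discrete Gaussians in periodic dimer models, preprint (2025).
\bibitem[BB]{BB} A. I. Bobenko, N. Bobenko, Dimers and M-curves: limit shapes from Riemann surfaces, arXiv:2407.19462.
\bibitem[BGG]{BGG} G. Borot, V. Gorin, A. Guionnet, Macroscopic asymptotics in discrete beta-ensembles and random tilings, arXiv:2601.16377.
\bibitem[CD]{CD} D. Chelkak, Z. Deiman, Domino tilings of black-and-white Temperleyan cylinders, arXiv:2601.13332.
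\bibitem[CKP]{CKP} H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001).
\bibitem[CLP]{CLP} H. Cohn, M. Larsen, J. Propp, The shape of a typical boxed plane partition, New York J. Math. 4 (1998).
\bibitem[Fay]{Fay} J. Fay, Theta functions on Riemann surfaces, Lecture Notes in Math. 352, Springer, 1973.
\bibitem[Gor]{Gor} V. Gorin, Lectures on random lozenge tilings, Cambridge University Press, 2021.
\bibitem[Hua]{Hua} J. Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.
\bibitem[Ken]{Ken} R. Kenyon, Local statistics of lattice dimers, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem[KO]{KO} R. Kenyon, A. Okounkov, Limit shapes and the complex Burgers equation, Acta Math. 199 (2007).
\bibitem[Nic]{Nic} M. Nicoletti, Temperleyan domino tilings with holes, arXiv:2503.12082.
\bibitem[Oko]{Oko} A. Okounkov, Noncommutative geometry of random surfaces, arXiv:0907.2322.
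\bibitem[OR]{OR} A. Okounkov, N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, J. Amer. Math. Soc. 16 (2003).
\end{thebibliography}
\end{document}
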